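\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\g}{\mathfrak g}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pl}{\operatorname{Pl}}
\newcommand{\PlGH}{\operatorname{Pl\text{-}GH}}
\newcommand{\PlCSP}{\operatorname{Pl\text{-}\#CSP}}
\newcommand{\PlHol}{\operatorname{Pl\text{-}Holant}}
\newcommand{\T}{{\mathsf T}}

\title{Flag Varieties of Planar Gadgets and the\\ Universality of Matchgates on Every Finite Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
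\maketitle

\begin{abstract}
We classify planar counting problems with complex weights, constraints of any arity and any finite domain, under a hypothesis on a single gadget. If a finite constraint set $\F$ contains an entrywise positive nonsingular matrix, then planar \#CSP$(\F)$ is either \#P-hard or a bounded product of planar perfect matching sums, obtained by fixed local substitutions of matchgates. The same holds for planar Holant problems, where equality constraints are absent, once one quaternary gadget is invertible and has a spectral gap with nondegenerate eigenvectors. When $\F$ is one positive symmetric matrix, this is the dichotomy of Cai and Tang.

The proof shows that the gadgets with $k$ dangling edges fill out a flag variety, which maps to a bounded number of Grassmannians. If one of them parametrizes subspaces of bounded dimension, we simulate arbitrary linear circuits. Otherwise each underlying vector space splits over the dangling edges, and its spin module supplies the matchgates. We then extend the dichotomy to a class of complex symmetric matrices that contains all nonnegative ones.
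\end{abstract}

\section{Introduction}

A symmetric $n\times n$ matrix $M$ assigns to a multigraph $G$ the partition function
\[
Z_M(G)=\sum_{\sigma:V(G)\to[n]}\ \prod_{uv\in E(G)}M_{\sigma(u)\sigma(v)} .
\]
On general graphs its complexity is known for every complex $M$~\cite{CCL}. Write $\PlGH(M)$ for the restriction to planar graphs. Planarity brings a new algorithm: the FKT method counts weighted perfect matchings~\cite{Kas}, and Valiant's matchgates carry it to many other problems~\cite{Val}. The basic question is whether matchgates explain everything that planarity makes easy.

The question also arises in two wider frameworks. In $\PlCSP(\F)$, constraints from $\F$ are joined to variables by a plane bipartite graph. In $\PlHol(\F)$, constraints sit at the vertices of a plane graph and the variables are its edges. In both, a constraint reads its arguments in cyclic order and may be rotated but not reflected. On the Boolean domain, matchgates are universal for $\PlCSP$~\cite{CF}, though not for all of $\PlHol$~\cite{CFGW}.

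On larger domains, partial results for $\PlGH$~\cite{CM,CMY,MCT} led to a theorem of Cai and Tang~\cite{CT}, proved independently by Liu and Meng~\cite{LM}. For an entrywise positive nonsingular symmetric $M$, the problem is \#P-hard unless $M$ is a tensor product of Ising matrices $\left(\begin{smallmatrix}a&b\\b&a\end{smallmatrix}\right)$, up to a permutation. In that case $Z_M$ is a product of perfect matching sums. Both papers deduce a classification of all nonnegative symmetric matrices. Their methods use one symmetric binary constraint, the positivity of its entries, and the equality constraints that make entrywise products available. Holant problems on general graphs have since been classified on every domain~\cite{Zhou}. The planar classification is open, and tractability there is undecidable unless $\mathrm{FP}=\#\mathrm P$~\cite{Whi}.

We show that a single positive nonsingular matrix forces the universality of matchgates, whatever complex constraints accompany it. The equality constraints are not needed either.

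Every planar instance has an \emph{upright} drawing, in which the legs of each constraint point upwards and each wire has finitely many local minima and maxima, called cups and caps. A \emph{matchgate substitution} replaces each wire by a fixed number of parallel edges. It replaces each constraint, cup and cap by a weighted planar graph that depends only on its label. A problem is \emph{matchgate solvable} if, for a fixed finite list of substitutions, the value of every instance is the product of the resulting perfect matching sums. We allow three preparatory steps, which take polynomial time and change the value by known nonzero factors. Equalities are split into equalities of arity at most three. Constraints are carried across wires and merged into groups of bounded size (Lemma~\ref{lem:move}); an instance without a suitable grouping will have value $0$. For Holant problems, wires are bundled in pairs. A matchgate solvable problem is computable in polynomial time by FKT.

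Call a square matrix \emph{gapped} if it is nonsingular and has an algebraically simple eigenvalue whose modulus exceeds that of all the others. The left and right eigenvectors for this eigenvalue are its \emph{dominant} vectors.

\begin{theorem}[Dichotomy for complex constraints of any arity]\label{thm:main}
Let $\F$ be a finite set of complex-valued constraints on $[n]$.
\begin{enumerate}
\item Suppose that $\F$ contains an entrywise positive nonsingular matrix. More generally, suppose that some binary gadget of $\PlCSP(\F)$ is gapped, and its dominant vectors have nonzero entries and nonzero sums. Then $\PlCSP(\F)$ is \#P-hard or matchgate solvable.
\item Suppose that some quaternary gadget of $\PlHol(\F)$ has a gapped $n^2\times n^2$ signature matrix, and its dominant vectors, read as $n\times n$ matrices, are nonsingular with nonzero traces. Then $\PlHol(\F)$ is \#P-hard or matchgate solvable.
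\end{enumerate}
\end{theorem}

No symmetry, positivity, or closure under conjugation or reflection is required of the other constraints. The two cases are separated by the number of parameters of $k$-ary gadgets, which grows either exponentially or at most quadratically (Theorem~\ref{thm:core}). Appendix~\ref{app} allows zero entries, bipartite support and proportional rows.

\begin{theorem}[Dichotomy beyond nonnegative matrices]\label{thm:gh}
Let $M$ be a complex symmetric matrix. Suppose that any two nonzero rows whose absolute values are proportional are positive multiples of each other. Then $\PlGH(M)$ is \#P-hard or computable in polynomial time by FKT.
\end{theorem}

Every nonnegative symmetric matrix satisfies this hypothesis. The proofs use neither the theorems of~\cite{CT,LM} nor any earlier planar hardness result. The explicit list of Ising tensors in the nonnegative case is due to those papers, and we do not rederive it. We also do not classify $\PlGH(M)$ for every complex $M$: Hadamard matrices, for example, are not covered by Theorem~\ref{thm:gh}. Whether our criterion is decidable is left open.

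Like Cai and Tang, we study all realizable gadgets at once, but we do so in every arity. A gapped gadget lets us pass continuously from a wire to a cut wire. This puts all gadgets of one arity with nonzero sum into one irreducible variety, and that variety turns out to be homogeneous (Section~\ref{sec:variety}). It is governed by finitely many sequences of Grassmannians (Section~\ref{sec:grass}). A sequence whose subspaces have bounded dimension gives \#P-hardness (Section~\ref{sec:hard}). If there is no such sequence, we obtain matchgates (Section~\ref{sec:match}).

Several ingredients have precedents. Interpolation along words appears in~\cite[Section 2.2]{Zhou}, and the orbit argument in Lemma~\ref{lem:group} is standard for algebraic monoids~\cite{Put}. An alternative between free fermions and exponential growth is known for Lie algebras generated by Pauli operators~\cite{ACEB}. Sequences of linearly embedded Grassmannians are studied in~\cite{PT}, and the connection between spin groups and matchgates is from~\cite{Kni,JM}.

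\section{Preliminaries}

\subsection{Definitions and Notations}

All weights lie in a fixed finitely generated field $\K\subset\C$, closed under conjugation and represented exactly as in~\cite[Appendix A]{CMY}. Reductions are polynomial-time Turing reductions. Closures are Zariski closures. Every variety below is defined over the algebraic closure of $\K$. We choose points there, and enlarge $\K$ finitely often when necessary.

We treat both frameworks together. Let $A$ be a finite-dimensional unital algebra with a linear form $\tr$ such that $\tr(ab)$ is a nondegenerate symmetric pairing and $\tr(1)\ne0$. A \emph{box} of arity $k$ is a $k$-linear form on $A$, whose arguments are attached clockwise to the legs of a disc. The pairing identifies it with a vector in $A^{\otimes k}$. The \emph{vertex boxes}
\[
\tau_d(a_1,\dots,a_d)=\tr(a_1\cdots a_d)
\]
are always allowed. A \emph{network} is a plane graph whose nodes are boxes, and each wire contracts two legs by the inverse of the pairing. A network with $k$ dangling wires in the outer face is a \emph{gadget}; its value is a box of arity $k$. The problem $\Pl(\F)$ asks for the value of a closed network over $\F$.

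For $A=\C^n$ with $\tr$ the sum of coordinates, $\tau_d$ is equality and $\Pl(\F)=\PlCSP(\F)$. Holant problems will correspond to the algebra of $n\times n$ matrices.

Dividing the legs of a box into two intervals makes it an operator, and stacking is composition. Thus $\tau_1$ is the unit of $A$ and $\tau_2$ is the identity $I$. Two unconnected copies of $\tau_1$ form the operator $J:a\mapsto\tr(a)1$, which cuts a wire. A unary box $x$ gives the operator $L_x:a\mapsto xa$. We write $z(\psi)=\psi(1,\dots,1)$.

\begin{definition}
A set $\F$ of boxes is \emph{gapped} if some binary gadget is a gapped operator whose dominant spectral projection is $a\mapsto\tr(\sigma a)\rho$, where $\rho,\sigma\in A$ are invertible and have nonzero traces.
\end{definition}

\subsection{Interpolation}

A box is \emph{available} if it can be added to a problem without increasing its complexity. The next lemma holds in the presence of any other fixed boxes, so it can be iterated.

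\begin{lemma}\label{lem:interp}
Let $g_1,\dots,g_r$ be gadgets, regarded as operators on one bundle of wires. Every $g$ in the closure of the cone over their nonempty products is available. For $A=\C^n$, the same holds for entrywise products of unary or binary gadgets.
\end{lemma}
\begin{proof}
An instance with $\ell$ copies of $g$ has value $p(g)$, with $p$ homogeneous of degree $\ell$. Let $\mu(x)$ list the polynomially many monomials of degree $\ell$ in the entries of $x$. Since $\mu(xg_i)$ is linear in $\mu(x)$, the span of the $\mu(w)$ over words of length at most $j$ is final as soon as it fails to grow once. We can therefore find words of polynomial length that give a basis for the span over all words. The vector $\mu(g)$ lies in this span. Hence $p(g)$ is a known linear combination of values $p(w)$ of planar instances.
\end{proof}

We use two standard facts about closures. A closed subsemigroup of an algebraic group is a subgroup, so an inverse lies in the closure of the positive powers. Also, the closure of the positive powers of a diagonal matrix contains every diagonal matrix with the same zeros whose nonzero entries satisfy the same multiplicative relations.

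\begin{lemma}\label{lem:fg}
A dense subgroup $\Gamma\subseteq G(\K)$ of a connected linear algebraic group $G$ contains a finitely generated dense subgroup.
\end{lemma}
\begin{proof}
Choose a finitely generated subgroup whose closure $H$ has maximal dimension. Adjoining an element of $\Gamma$ does not change the identity component $H^0$. So $H^0$ is normal in $G$, and the image of $\Gamma$ in $G/H^0$ is torsion. Torsion elements of a linear group over $\K$ have bounded order, because only finitely many roots of unity have bounded degree over $\K$. The connected group $G/H^0$ thus has finite exponent and is trivial.
\end{proof}

\subsection{Moving Boxes}

A \emph{partner} of a box $f$ is a gadget $f'$ whose gluing with $f$ has nonzero value. If $f$ has no partner, every closed network containing it has value $0$. Otherwise fix a partner. Let $R_f$ be the box formed by $f$ and $f'$, side by side, with one bare wire running between them.

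\begin{lemma}\label{lem:move}
Let disjoint groups of boxes be chosen in a closed network, with members from a fixed finite set of boxes that have partners. In polynomial time we can replace each group by the tensor product of its members, at the cost of adding boxes $R_f$ and multiplying the value by a known nonzero constant.
\end{lemma}
\begin{proof}
Suppose $f$ faces a wire. On the other side of the wire, insert a new copy of $f$ glued to $f'$; this multiplies the value by a known nonzero constant. Now regard the old $f$, a piece of the wire, and $f'$ as one box $R_f$. The new $f$ lies beyond the wire, and all its legs run to $R_f$. By repeating this move we carry $f$ along any curve.

Draw curves from the members of each group to a common point, with polynomially many crossings in all. A crossing with a wire costs one move, and a crossing with an earlier curve costs a bounded number.
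\end{proof}

\subsection{Known Results}\label{sec:known}

\paragraph{Flag varieties.}
See~\cite{FH} for the following facts. Let $P$ be an irreducible module of a semisimple Lie algebra, with highest weight $\sum_{\alpha\in\mathcal I}m_\alpha\omega_\alpha$, where the $\omega_\alpha$ are fundamental weights and $m_\alpha>0$. Let $V_\alpha$ be the fundamental modules. There is an embedding
\begin{equation}\label{eq:cartan}
P\subseteq\bigotimes_{\alpha\in\mathcal I}V_\alpha^{\otimes m_\alpha},\qquad v=\bigotimes_{\alpha\in\mathcal I}v_\alpha^{\otimes m_\alpha},
\end{equation}
where $v$ and $v_\alpha$ are highest weight vectors. The orbit $F$ of $[v]$ is closed, and it maps onto the orbit $Y_\alpha$ of $[v_\alpha]$. The Picard group of $F$ is freely generated by the pullbacks $\mathcal L_\alpha$ of the hyperplane classes of the $Y_\alpha$. The globally generated classes are their nonnegative combinations, the hyperplane class of $F$ is $\sum m_\alpha\mathcal L_\alpha$, and $H^0(F,\mathcal L_\alpha)=V_\alpha^*$.

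A root $\gamma$ is a \emph{tangent root} if its root space moves $[v]$. The points of $F$ with nonzero $v$-coordinate form the \emph{big cell}. They are uniquely of the form $\exp(\sum x_\gamma)v$, with $x_\gamma$ in the tangent root spaces, and this parametrization has a polynomial inverse.

If the simple ideal acting on $V_\alpha$ has rank greater than $8$, it is $\fsl(W)$, $\mathfrak{sp}(W)$ or $\mathfrak{so}(W)$. Then $Y_\alpha$ is a variety of $r$-dimensional subspaces of $W$, which are isotropic if $W$ has a form. Replacing $W$ by its dual if necessary, we take $r\le\frac12\dim W$. In the \emph{spinor case} the form is symmetric, the subspaces are maximal isotropic, and $V_\alpha$ is a spin or half-spin module. In all other cases $V_\alpha\subseteq\Lambda^rW$.

\begin{theorem}[Demazure~\cite{Dem}]\label{thm:dem}
In this situation, with $r>1$, the Lie algebra of $\operatorname{Aut}(Y_\alpha)$ is the given simple ideal. The only exception is the spinor case of $\mathfrak{so}_{2\ell+1}$, where it is $\mathfrak{so}_{2\ell+2}$.
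\end{theorem}

\paragraph{Matchgates.}
Let $\widehat W=\widehat B\oplus\widehat B'$ be a sum of two dual isotropic spaces for a symmetric form. An ordered basis of $\widehat B'$ identifies the spin module $\Lambda\widehat B'$ with $(\C^2)^{\otimes d}$. Its unit $|0\cdots0\rangle$ is the pure spinor annihilated by $\widehat B$. An element of $\mathfrak{so}(\widehat W)$ that involves only an interval of basis vectors and their duals acts only on the corresponding tensor factors. For generic $g$ in the spin group, the entries of $g|0\cdots0\rangle$ are proportional to the principal sub-Pfaffians of a skew matrix. Hence $g|0\cdots0\rangle$ and $\langle0\cdots0|g$ satisfy the matchgate identities for every $g$. A signature satisfying these identities is realized by an explicitly constructible planar matchgate~\cite{CG}.

\section{The Variety of Planar Gadgets}\label{sec:variety}

Fix a gapped set $\F$, possibly infinite, with entries in $\K$. Let $\cX_k$ be the closure of the set of scalar multiples of $k$-ary gadgets. By continuity, any network of boxes from these sets again has its value in one of them. Let $X_k$ be the closure of $\{\psi\in\cX_k:z(\psi)\ne0\}$, and write $X$ for the union of the $X_k$. An irreducible subset of $\cX_k$ lies in $X_k$ as soon as it contains one point with $z\neq0$.

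\subsection{Cutting a Wire Continuously}

\begin{lemma}\label{lem:curve}
There are polynomial curves $\lambda(t)=t^N$ and $y(t)$ in $X_2$ with the following properties.
\begin{enumerate}
\item The operator $N$ is diagonalizable with nonnegative integer eigenvalues. Moreover, $\lambda(0)a=\tr(a)\rho$ for some $\rho\in X_1$ with $\tr\rho=1$, and $\tr\circ\lambda(t)=\tr$.
\item We have $y(1)=I$, and $y(0)$ is a nonzero multiple of $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Scale the gapped gadget $T$ so that its eigenvalues are $\mu_0=1$ and $\mu_1,\mu_2,\dots$ of smaller modulus. The closure of its powers contains its semisimple part. The vector $(-\log|\mu_i|)_i$ satisfies the integer linear equations given by the multiplicative relations among the $\mu_i$. So some integer vector with the same signs satisfies them too. This gives a curve $t^N$ in $\cX_2$ whose value at $0$ is the dominant projection $a\mapsto\tr(\sigma a)\rho$.

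Attaching a unit to the output of this projection shows that $\sigma\in\cX_1$. Conjugate the curve by $L_\sigma$, and rename $\sigma\rho$ as $\rho$. This gives $\lambda$, and $\rho$ is still invertible. Put $x(t)=\lambda(t)1$, so that $x(1)=1$ and $x(0)=\tr(1)\rho$. Take $y(t)=\operatorname{adj}(L_{x(t)})\lambda(t)$. Both curves pass through $I$, and $z(I)\ne0$, so they lie in $X_2$.
\end{proof}

Two networks with the same dangling wires and the same boxes, apart from vertex boxes, have a \emph{superposition}. Draw them on top of each other, with the common boxes in the same places and with transversal crossings. Turn each crossing into a $\tau_4$, and join the two wires at each common leg by a $\tau_3$. Place a box $y(t_e)$ on every piece $e$ of wire of either drawing. Setting $t_e=1$ on one drawing and $t_e=0$ on the other gives a nonzero multiple of the first. Thus the two networks lie in one irreducible family.

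Call a finite list $\mu$ of boxes from the sets $\cX_j$ \emph{neutral} if some closed network, whose boxes are those of $\mu$ together with boxes from $X$, has nonzero value. The empty list is neutral.

\begin{lemma}\label{lem:irr}
Each $X_k$ is irreducible. If $\mu$ is neutral, every network whose boxes are those of $\mu$ together with boxes from $X$ has its value in $X$.
\end{lemma}
\begin{proof}
Let $C,C'$ be irreducible components of $X_k$. Form a network in which a box from $C$ is joined to the dangling wires, while a box from $C'$ has units on all its legs. Form a second network with the roles exchanged. Superpose them and let the two boxes range over $C$ and $C'$. This gives an irreducible subset of $\cX_k$ that contains dense subsets of both components. Hence $C=C'$.

For the second claim, let $\Omega$ be a nonzero closed network witnessing neutrality, and let $\Omega'$ be the given network, of arity $k$. Add to $\Omega$ a set of $k$ dangling wires ending in units. Add to each network the $X$-boxes of the other, with units on their legs. Superpose the two, and let all the $X$-boxes vary. The family is irreducible. When the added boxes are tensor powers of $1$, its members include a multiple of $\Omega$ with $z\ne0$, and a nonzero multiple of $\Omega'$. So the family lies in $X_k$, and $\Omega'\in X_k$.
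\end{proof}

In particular, $X$ is closed under forming networks.

\subsection{The Groups}

We call the legs of a vector in $A^{\otimes k}$ its \emph{sites}, and we call $v=\rho^{\otimes k}$ the \emph{vacuum}. Write $N_i$ and $\lambda_i$ for $N$ and $\lambda$ acting on site $i$. For $S\subseteq[k]$, let $\iota_S:A^{\otimes|S|}\to A^{\otimes k}$ insert $\rho$ at the sites outside $S$, and let $\pi_S$ apply $\tr$ at those sites. Then
\begin{equation}\label{eq:proj}
\pi_S\iota_S=\mathrm{id},\qquad \iota_S\pi_S=\prod_{l\notin S}\lambda_l(0).
\end{equation}
As operators on $A^{\otimes k}$, the elements of $X_{2k}$ form an irreducible closed monoid. Its invertible elements form a dense connected algebraic group $G_k$. Acting on any interval of $j$ sites embeds $G_j$ in $G_k$.

\begin{lemma}\label{lem:group}
Any finite subset of $X_{2k}$ is available over some finite subset of $\F$. If $S,S'\subseteq[k]$ have the same size, then $g\iota_S=\iota_{S'}$ for some $g\in G_k$.
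\end{lemma}
\begin{proof}
The $\K$-multiples of gadgets that lie in $G_k$ are dense in it. Lemmas~\ref{lem:fg} and~\ref{lem:interp} give the first claim.

Put $j=|S|$, and let $G_k$ act by composition on the operators $A^{\otimes j}\to A^{\otimes k}$ in $X_{j+k}$. Any such operator $f$ equals $(f\pi_S)\iota_S$, and $f\pi_S\in X_{2k}$. So the orbit of $\iota_S$ is dense, and so is that of $\iota_{S'}$. Orbits are open in their closures, so these two coincide.
\end{proof}

\subsection{Responses Form a Flag Variety}

The \emph{response} of $\psi\in X_k$ is the function that sends $\chi\in X_k$ to the value of $\chi$ glued to $\psi$. By Lemma~\ref{lem:irr}, the value of a closed network over $X$ depends only on the responses of its boxes. Let $P_k$ be the linear span of the responses. Operators from $X$ act on these spaces. We use the same letter for a box and its response.

\begin{lemma}\label{lem:flag}
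The group $G_k$ acts irreducibly on $P_k$. For a suitable Borel subgroup, whose maximal torus contains all the $\lambda_i$, the vacuum is a highest weight vector and $z$ is its coordinate. The nonzero responses form the cone over the orbit $F_k$ of $[v]$. Every nonzero linear form on $P_k$ given by a box of $X_k$ is a multiple of $z\circ g$ for some $g\in G_k$.
\end{lemma}
\begin{proof}
For $\psi,\chi\in X_k$, the rank-one operator formed by $\psi$ and $\chi$ lies in the closure of $G_k$. These operators span $\operatorname{End}(P_k)$. So the action is irreducible, and the image of $G_k$ is reductive with scalar center.

The lowest eigenspace of $\sum_iN_i$ on $P_k$ is $\C v$, and $z$ is the projection onto it. Hence $v$ and $z$ are extremal weight vectors of $P_k$ and its dual, for any maximal torus containing the $\lambda_i$. Their projective orbits are closed. Finally, $\psi=(\psi z)v$ and $\chi=z\circ(v\chi)$, where $\psi z$ and $v\chi$ lie in the closure of $G_k$.
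\end{proof}

Let $\g_k$ be the Lie algebra of $G_k$, let $\fd_k=[\g_k,\g_k]$, and let $\fs_k$ be the semisimple image of $\fd_k$ in $\operatorname{End}(P_k)$. By Levi's theorem, $\fs_k$ lifts to a subalgebra of $\fd_k$. A \emph{special gate} is a product of exponentials of nilpotent elements of $\fd_k$. Special gates act transitively on $F_k$, and the element $g$ in Lemma~\ref{lem:flag} can be taken special.

A tangent root $\gamma$ of $F_k$ has integer values $\gamma(N_i)\ge0$, not all zero. Its \emph{support} is $\{i:\gamma(N_i)>0\}$. By~\eqref{eq:proj}, the tangent roots with support inside $S$ span the tangent space of $\iota_S(F_{|S|})$ at $[v]$. Their number therefore depends only on $|S|$. By inclusion and exclusion, the number of tangent roots whose support is exactly a given $j$-set is a constant $t_j$. Thus
\begin{equation}\label{eq:dim}
\dim F_k=\sum_{j\ge1}\binom kj t_j .
\end{equation}

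\section{The Coordinate Grassmannians}\label{sec:grass}

Apply~\eqref{eq:cartan} to $P_k$, and call the resulting data $\mathcal I_k$, $V_{k,\alpha}$ and $Y_{k,\alpha}$. The algebra $\g_k$ acts on $V_{k,\alpha}$ through its projection to $\fs_k$. In this section we show that the index set does not depend on $k$, once $k$ is large.

Let $s$ be the largest eigenvalue of $N$. The \emph{spread} of $N_i$ on a module is the difference between its largest and smallest eigenvalues. Its spread on a vector is defined in the same way, using the eigenvalues that occur in that vector.

\begin{lemma}\label{lem:spread}
Let $k\ge2$ and $\alpha\in\mathcal I_k$. The spread $s_{\alpha i}$ of $N_i$ on $V_{k,\alpha}$ is at most $s$. For some two-element set $S$, the pullback $\iota_S^*\mathcal L_\alpha$ is nonzero.
\end{lemma}
\begin{proof}
The spread of $N_i$ on $P_k$ is $\sum_\alpha m_\alpha s_{\alpha i}$, and it is at most $s$.

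Take $S=\{i,i'\}$ and $\xi=\iota_S\tau_2$. Closing the wire of $\lambda_i(t)\xi$ into a loop gives $\operatorname{Tr}\lambda(t)$, in which both $t^0$ and $t^s$ occur. So $N_i$ has spread $s$ on the response $\xi$. Write $\xi$ as a multiple of $\bigotimes\xi_\alpha^{\otimes m_\alpha}$. Spreads add under tensor products, so the spread on each $\xi_\alpha$ must be the full $s_{\alpha i}$.

Given $\alpha$, choose $i$ with $s_{\alpha i}>0$. This is possible because $\sum_iN_i$ is positive on every tangent root. The curve $\lambda_i(t)\xi$ lies in $\iota_S(F_2)$ and has nonconstant image in $Y_{k,\alpha}$.
\end{proof}

\begin{lemma}\label{lem:stable}
There is $k_0$ such that all $\mathcal I_k$ with $k\ge k_0$ can be identified with one set $\mathcal I$, with the following properties.
\begin{enumerate}
\item If $S\subseteq[k]$ and $j=|S|\ge k_0$, then $\iota_S$ induces a linear embedding $Y_{j,\alpha}\to Y_{k,\alpha}$.
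\item If $S$ is an interval, the submodule of $V_{k,\alpha}$ generated by $v_\alpha$ under $\fd_j$, acting on $S$, is isomorphic to $V_{j,\alpha}$.
\item Several disjoint intervals together generate the tensor product of these submodules.
\end{enumerate}
\end{lemma}
\begin{proof}
A connected group acts trivially on the Picard group. So by Lemma~\ref{lem:group}, the pullback $\iota_S^*$ depends only on $k$ and $j$. It preserves the hyperplane class. For $j\ge2$, Lemma~\ref{lem:spread} shows that it takes each $\mathcal L_\alpha$ to a nonempty sum of generators.

Hence $\sum_{\alpha\in\mathcal I_k}m_\alpha$ is nonincreasing in $k$, and is eventually constant. From then on, each generator pulls back to a single generator, and this map $\mathcal I_k\to\mathcal I_j$ is onto. The sizes $|\mathcal I_k|$ are bounded, so the map is eventually a bijection.

For an interval $S$, the map $F_j\to Y_{k,\alpha}$ is given by a $G_j$-stable space of sections of $\mathcal L_\alpha$. By irreducibility, this is the space of all sections. We obtain a linear embedding $V_{j,\alpha}\to V_{k,\alpha}$ that intertwines $\g_j$ up to a character, and characters vanish on $\fd_j$. This proves the second claim, and the first follows by Lemma~\ref{lem:group}. Disjoint intervals give commuting algebras. Together they generate a nonzero quotient of the tensor product, which is irreducible.
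\end{proof}

A \emph{block} is an interval of $k_0$ sites. For $\alpha\in\mathcal I$, lift the $\fsl_2$ of the simple root $\alpha$ to $\fd_{k_0}$, with standard basis $e,h,f$. It generates a two-dimensional module from $v_\alpha$, and it annihilates $v_\beta$ for $\beta\ne\alpha$. By Lemma~\ref{lem:stable}, the same is true of its copy on any block of a longer chain. The copies on $\nu$ disjoint blocks generate a \emph{code space}
\[
(\C^2)^{\otimes\nu}\subseteq V_{k,\alpha},\qquad |x_1\cdots x_\nu\rangle=f_1^{x_1}\cdots f_\nu^{x_\nu}v_\alpha .
\]
In particular, the simple ideal acting on $V_{k,\alpha}$ has rank at least $\lfloor k/k_0\rfloor$. For large $k$ it is classical. Let $W_{k,\alpha}$ be its natural module, let $B\subset W_{k,\alpha}$ be the subspace corresponding to $[v_\alpha]$, and put $r_{k,\alpha}=\dim B$. The dichotomy depends on whether all the sequences $r_{k,\alpha}$ tend to infinity.

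\section{Hardness Proof}\label{sec:hard}

In this section we fix $\alpha$ and $R$ such that $r_{k,\alpha}\le R$ for infinitely many $k$. We first find two-qubit gates on the code space.

\begin{lemma}\label{lem:gate}
For some $k_1$, the algebra $\fd_{k_1}$ has a subalgebra $\fsl_4$ that preserves the code space of the first and last blocks and acts on it as the full $\fsl_4$.
\end{lemma}
\begin{proof}
Choose $k$ with $r=r_{k,\alpha}\le R$, so large that there are $2r+1$ disjoint blocks and we are not in the spinor case. Write $W=W_{k,\alpha}$.

The orbit of $B$ under the $\mathrm{SL}_2$ of block $i$ is a line in the Grassmannian. It is therefore a pencil of subspaces sharing a hyperplane $B_i$ of $B$. The space $B_i$ is stable under this $\mathrm{SL}_2$, and $h_i$ acts on $B/B_i$ by $1$. For $j\ne i$, the elements $e_j,h_j$ preserve $B$ and commute with block $i$, so they preserve $B_i$.

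Suppose $B_i\neq B_j$. Then $B/B_i\cong B_j/(B_i\cap B_j)$ is a one-dimensional quotient, for $e_j$ and $h_j$, of the $\fsl_2$-module $B_j$. Such a quotient has $h_j$-weight at most $0$, whereas $B/B_j$ has weight $1$. So linear forms on $B$ that define distinct hyperplanes $B_i$ are joint eigenvectors of the $h_j$ with distinct eigenvalues. They are linearly independent. Hence there are at most $r$ distinct hyperplanes, and three blocks share one hyperplane $B^-$.

These three blocks generate from $B/B^-$ a submodule $D\cong(\C^2)^{\otimes3}$ of $W/B^-$. Let $D'\cong(\C^2)^{\otimes2}$ be the submodule generated by the first two, and let $B^+\subset W$ be its preimage.

If $W$ has a form, then $B^+$ is isotropic. Indeed, $D\subseteq(B^-)^\perp/B^-$. A symmetric form vanishes on $D$, since every invariant form on $(\C^2)^{\otimes3}$ is alternating. An alternating form vanishes on $D'$, since every invariant form on $(\C^2)^{\otimes2}$ is symmetric.

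In every case, then, the classical algebra contains an $\fsl_4$ that annihilates $B^-$, preserves $B^+$, and acts fully on $D'$. It acts fully on $\Lambda^{r-1}B^-\wedge B^+$, which is the code space of the two blocks.

By Lemma~\ref{lem:group}, some $g\in G_k$ moves the contents of these two blocks to the first and last blocks, when all other sites are in the vacuum. Each code space is spanned by the images of such product states, so $g$ maps one code space onto the other. Conjugate the $\fsl_4$ by $g$, lift it to $\fd_k$, and put $k_1=k$.
\end{proof}

\begin{lemma}\label{lem:hard}
The problem $\Pl(\F_0)$ is \#P-hard for some finite $\F_0\subseteq\F$. Moreover, $\dim F_k=2^{\Omega(k)}$.
\end{lemma}
\begin{proof}
Take $\nu$ blocks separated by gaps of $k_1-2k_0$ sites. Place the algebra of Lemma~\ref{lem:gate} on the interval from block $i$ to block $i+1$. By Lemma~\ref{lem:stable}, it acts on the code space as $\fsl_4$ on qubits $i$ and $i+1$. These algebras generate $\fsl_{2^\nu}$. So the projectivized code space lies in $Y_{k,\alpha}$, which gives the dimension bound.

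\emph{A circuit that counts.} Let $\varphi$ be a Boolean formula of NAND gates with at least one rejecting assignment. Let $n_b$ count the assignments with output $b$. We use four invertible two-qubit matrices:
\begin{itemize}
\item a source, with $|00\rangle\mapsto|00\rangle+|10\rangle$;
\item a copy, with $|x0\rangle\mapsto|xx\rangle$;
\item the swap;
\item a matrix $Q$ with $(I\otimes\langle0|)Q|xy\rangle=|\mathrm{NAND}(x,y)\rangle$, whose second output is afterwards only swapped.
\end{itemize}
The last exists because its two prescribed rows are independent. These matrices give a polynomial-size circuit on adjacent qubits whose output on $|0\cdots0\rangle$ has amplitude $n_b$ at $|b0\cdots0\rangle$. Its transpose $C$ satisfies $\langle0\cdots0|C|b0\cdots0\rangle=n_b$.

Each gate is a scalar times a fixed product of unipotent elements of $\mathrm{SL}_4$. So, up to a nonzero scalar, $C$ is the action of a product $\prod_j\exp(x_j)$. The $x_j$ are translates of finitely many fixed nilpotent elements of $\fd_{k_1}$. Put $C(\varepsilon)=\prod_j\exp(\varepsilon x_j)$.

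\emph{Isolating one factor.} Consider the polynomial
\[
\Phi(\varepsilon,t)=z\bigl(C(\varepsilon)\exp(tf_1)v\bigr).
\]
Its degree is polynomial in the size of $\varphi$. At nonnegative integers $\varepsilon,t$, it is the value of a network built from $\lambda(0)$ and powers of finitely many fixed elements of $G_{k_1}$ and $G_{k_0}$. By Lemma~\ref{lem:group} and interpolation, an oracle for a fixed problem $\Pl(\F_0)$ computes $\Phi$.

Let $z_\beta$ be the $v_\beta$-coordinate on $V_{k,\beta}$. By~\eqref{eq:cartan}, $z(gv)=\prod_\beta z_\beta(gv_\beta)^{m_\beta}$ for special gates $g$. For $g=\prod_i\exp(t_if_i)$, the left side is $1$, and $g$ fixes $v_\beta$ for $\beta\ne\alpha$. Hence $z_\alpha(gv_\alpha)=1$ identically, and $z_\alpha$ restricts to $\langle0\cdots0|$ on the code space.

Since $\exp(tf_1)$ fixes $v_\beta$ for $\beta\neq\alpha$, only one factor of $\Phi$ depends on $t$:
\[
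\Phi(\varepsilon,t)=c(\varepsilon)\bigl(a_0(\varepsilon)+t\,a_1(\varepsilon)\bigr)^{m_\alpha},
\qquad a_b(\varepsilon)=\langle0\cdots0|C(\varepsilon)|b0\cdots0\rangle .
\]
Here $\Phi(0,0)=1$, so $c$ and $a_0$ are nonzero polynomials. Therefore
\[
\frac{\partial_t\Phi(\varepsilon,0)}{\Phi(\varepsilon,0)}=m_\alpha\,\frac{a_1(\varepsilon)}{a_0(\varepsilon)} .
\]
Cancel common factors and set $\varepsilon=1$, where $a_0\ne0$. We obtain $n_1/n_0$. The sum $n_0+n_1$ is known, so we have counted the satisfying assignments of $\varphi$.
\end{proof}

\section{Recovering the Matchgates}\label{sec:match}

Now assume that $r_{k,\alpha}\to\infty$ for every $\alpha\in\mathcal I$. Until Lemma~\ref{lem:subst} we fix $\alpha$ and omit it from the notation. A chain or interval is \emph{long} if its length exceeds a sufficiently large constant, which we increase finitely often. Choose a weight basis of $W=W_k$; the subspace $B$ is spanned by some of its vectors.

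\subsection{Splitting the Natural Module over the Sites}

\begin{lemma}\label{lem:rank}
In a long chain, each $N_i$ has an eigenvalue on $W$ of multiplicity at least $\dim W-4s$. Moreover, $t_j=0$ for all $j\ge3$.
\end{lemma}
\begin{proof}
Let $x_1\le\dots\le x_q$ be the eigenvalues of $N_i$ on $W$. The differences $\delta_j=x_{q+1-j}-x_j$, for $j\le r$, are nonnegative and nonincreasing. They are integers, being values of elements of the root lattice.

Outside the spinor case, the spread of $N_i$ on $V_{k,\alpha}$ is $\sum_{j\le r}\delta_j$. In the spinor case the weights are $\frac12(\pm1,\dots,\pm1)$, possibly with a parity condition, and the spread is at least $\frac12\sum_{j\le r-2}\delta_j$. Lemma~\ref{lem:spread} now gives $\delta_{2s+1}=0$ once $r\ge2s+3$. This is the first claim.

It follows that the basis vectors of $W$ have at most $4sk+1$ distinct eigenvalue patterns under $(N_1,\dots,N_k)$. Every root is a difference of two weights of $W$, so at most $(4sk+1)^2$ supports occur in its simple ideal. If $t_j\neq0$, then $\binom kj\le|\mathcal I|(4sk+1)^2$ for all large $k$. Hence $j\le2$.
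\end{proof}

Subtract this eigenvalue from $N_i$; it is already zero if $W$ has a form. Call a basis vector \emph{active at $i$} if its eigenvalue is now nonzero. Let $E_i$ be the span of the vectors active at $i$, and let $E_0$ be the span of those that are nowhere active. Thus $\dim E_i\le4s$ for $i\ge1$. Put
\[
W_S=E_0+\sum_{i\in S}E_i .
\]

\begin{lemma}\label{lem:split}
In a long chain, $W=E_0\oplus E_1\oplus\dots\oplus E_k$. For $i\ge1$, the space $B\cap E_i$ is the sum of the negative eigenspaces of $N_i$. For $|S|\ge k_0$, the map $\iota_S$ identifies $Y_{|S|}$ with the variety $Y(W_S)$ of subspaces
\[
B'\oplus\bigoplus_{l\notin S}(B\cap E_l),
\]
where $B'$ ranges over the orbit of $B\cap W_S$ under the classical group of $W_S$.
\end{lemma}
\begin{proof}
The tangent roots of $Y$ are the differences $\operatorname{wt}(w')-\operatorname{wt}(w)$ for basis vectors $w\in B$ and $w'\notin B$. The only exception is that $w'$ may not be dual to $w$ under a symmetric form. All these roots are nonnegative on $N_i$. Since $r\ge4s+2$, at least two basis vectors in $B$ and two outside it are inactive at $i$. Hence $N_i\le0$ on $B$, and $N_i\ge0$ on the other basis vectors. The support of such a root is therefore the set of sites at which $w$ or $w'$ is active.

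Suppose a vector is active at both $i$ and $j$. Pairing it with vectors on the other side of $B$ gives at least $r-1$ tangent roots whose support contains $\{i,j\}$. By Lemma~\ref{lem:rank}, their support equals $\{i,j\}$. So $r-1\le t_2$, which fails in a long chain.

By~\eqref{eq:proj}, $\iota_S\pi_S$ is the limit of $\prod_{l\notin S}\lambda_l(t)$. On the big cell of $Y$, this limit deletes the root components whose support is not contained in $S$. The remaining roots are the tangent roots in the classical algebra of $W_S$. Taking closures gives the last claim.
\end{proof}

\begin{lemma}\label{lem:local}
In a long chain, $E_0=0$. For a long interval $S$, the algebra $\fd_{|S|}$ acts on $W_S$ as its full classical algebra. If an interval $S$ of any length has long intervals on both sides, then $\fd_{|S|}$ preserves $W_S$ and annihilates $E_l$ for $l\notin S$.
\end{lemma}
\begin{proof}
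Write $\g_S$ for $\g_{|S|}$ acting on an interval $S$. It commutes with $N_l$ for $l\notin S$, so it preserves $W_S$ and each such $E_l$.

Let $S$ be long and put $j=|S|$. The image of $\g_S$ in the Lie algebra of $\operatorname{Aut}(Y_j)$ is the simple ideal of $\fs_j$ belonging to $\alpha$. By Lemma~\ref{lem:split}, this image is contained in the classical algebra of $W_S$. By Theorem~\ref{thm:dem}, the two are equal, unless they are $\mathfrak{so}_{2\ell+1}$ and $\mathfrak{so}_{2\ell+2}$.

Suppose this exception does not occur for two long intervals $S,S'$ partitioning the chain. Then $W_S$ is irreducible under $\g_S$, and its dimension exceeds that of each $E_l$. So it is an isotypic component of $W$. The commuting algebra $\g_{S'}$ preserves it and acts on it by scalars. Thus $E_0$ is a proper $\g_{S'}$-submodule of the irreducible module $W_{S'}$, and $E_0=0$.

If $W$ is orthogonal of odd dimension, then so is every $W_S$, because each $E_i$ with $i\ge1$ has even dimension. The exception cannot occur, so $E_0=0$, which contradicts the odd dimension. Hence $W_k$ is not of this type for any large $k$. After increasing the meaning of long, the exception never occurs. This proves the first two claims.

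For the last claim, the same isotypic argument shows that $\g_S$ acts by scalars on the part of $W$ to the left of $S$, and by scalars on the part to the right. Its derived algebra acts by zero on both.
\end{proof}

\subsection{Identifying the Sites}

We reserve a long interval at each end of the chain. These sites remain in the vacuum, and all operations take place between them.

\begin{lemma}\label{lem:ident}
The spaces $E_i$ between the reserved intervals, for all chain lengths, can be identified with a single space $E$, preserving $N$ and any form, so that the following hold.
\begin{enumerate}
\item Inserting a vacuum site inserts a summand $E$ into $W$, and adds the negative eigenspaces of that summand to each subspace in $Y$.
\item Each $x\in\fd_j$ acts on its $j$ summands by a matrix that depends neither on their position nor on the length of the chain.
\end{enumerate}
\end{lemma}
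\begin{proof}
We first show that, for large $j=|S|$, the map $\iota_S$ is induced by a linear isomorphism $\phi_S:W_j\to W_S$.

For $S=[j]$, Lemma~\ref{lem:local} says that $W_S$ is a natural module for the same simple algebra as $W_j$. So it is isomorphic to $W_j$ or, in type $\fsl$, to its dual. We remove the second possibility by dualizing $W_k$ when necessary, successively in $k$. The isomorphism matches the negative eigenspaces of $\sum N_i$, hence the vacuum subspaces. By equivariance it induces $\iota_S$.

For general $S$, take $g\in G_k$ with $g\iota_{[j]}=\iota_S$. The space $W_S$ is the span of the members of $Y(W_S)$ modulo their common intersection. So the action of $g$ on $W$ induces an isomorphism $W_{[j]}\to W_S$, which we compose with $\phi_{[j]}$.

Each $\phi_S$ is unique up to a scalar, and it preserves any form up to a scalar. It intertwines $N_i$ with $N$ at the $i$-th site of $S$. Use the maps $\phi_{[k]}$ to regard $W_k$ as a subspace of $W_{k+1}$, scaling the forms to agree.

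For a position $p$ beyond the left reserved interval, let $\theta_p:W_k\to W_{k+1}$ induce the insertion of a vacuum site at $p$. It is a scalar on $W_{[p-1]}$, and we normalize that scalar to $1$. The maps $\theta_p$ for different $k$ then agree, and they preserve any form. Each sends $E_i$ to $E_{i+1}$ for $i\ge p$.

Inserting twice at $p$ is the same as inserting at $p$ and then at $p+1$. So
\[
\theta_p\theta_p=\theta_{p+1}\theta_p ,
\]
where the scalar is $1$ because both sides are the identity on the left reserved interval. Hence $\theta_p$ and $\theta_{p+1}$ agree on $E_i$ for every $i\ge p+1$. The isomorphism $\theta_p:E_i\to E_{i+1}$ is thus the same for all $p\le i$. Use these isomorphisms to identify the $E_i$. The first claim now follows from Lemma~\ref{lem:split}.

Inserting a vacuum site to the left or right of an interval commutes with the action of $\g_j$ on that interval. The corresponding linear map intertwines the two actions up to a character of $\g_j$, which vanishes on $\fd_j$. This gives the second claim.
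\end{proof}

\begin{lemma}\label{lem:subst}
There are finitely many matchgate substitutions, defined on all boxes of $X$, such that the value of every upright closed network over $X$ is the product of their perfect matching sums. For boxes $f$ of bounded arity with $z(f)\ne0$, the matchgates can be computed from $f$ in polynomial time.
\end{lemma}
\begin{proof}
Fix $\alpha$. In the spinor case put $\widehat W=W$. Otherwise put $\widehat W=W\oplus W^*$, with its split symmetric form, so that the spin module is $\Lambda W$. In both cases $V_{k,\alpha}$ lies in the spin module of $\widehat W$. The vector $v_\alpha$ is the pure spinor annihilated by the negative eigenspaces of the $N_i$.

The space $\widehat W$ is an orthogonal sum over the sites. Each working site therefore contributes a factor $(\C^2)^{\otimes d_\alpha}$ to the spin module, for a fixed $d_\alpha$. We have $v_\alpha=|0\cdots0\rangle$ and $z_\alpha=\langle0\cdots0|$.

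By~\eqref{eq:cartan}, $P_k$ embeds in the tensor product of $m_\alpha$ copies of each of these spin modules. We claim that three operations act separately on every copy, as follows.
\begin{enumerate}
\item A special gate $g$ on $j$ sites acts on those sites by a fixed element $\widehat g_\alpha$ of their spin group.
\item Inserting $\rho$ at a new site inserts $|0^{d_\alpha}\rangle$.
\item Applying $\tr$ at a site applies $\langle0^{d_\alpha}|$.
\end{enumerate}
The first statement follows from Lemmas~\ref{lem:local} and~\ref{lem:ident}. It suffices to check the others on responses with $z=1$, since these span $P_k$. Such a response is a tensor product of pure spinors with vacuum coefficient $1$. Both operations preserve $z$, so we need only check them projectively. For insertion, this is Lemma~\ref{lem:ident}. On the spin module, $|0^{d_\alpha}\rangle$ is the unique lowest eigenvector of $N_p$ at site $p$. Hence $\lambda_p(0)$ acts as $|0^{d_\alpha}\rangle\langle0^{d_\alpha}|$, and the third statement follows from the second and~\eqref{eq:proj}.

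By Lemma~\ref{lem:flag}, each $f\in X_j$ has the same response as $c\,gv$, for a scalar $c$ and a special gate $g$. This includes the cup $\tau_2$. Likewise the cap has the same response as $c\,z\circ g$, for some $c$ and some special $g$. Assign to $f$ the matchgates $\widehat g_\alpha|0\cdots0\rangle$, and to the cap the matchgates $\langle0\cdots0|\widehat g_\alpha$.

Read an upright network from bottom to top. A box or cup inserts vacuum sites and then applies a special gate. A cap applies a special gate and then $\tr$ at two sites. The reserved sites are untouched and contribute $1$. By the three statements, the value is
\[
\Bigl(\prod c\Bigr)\prod_{\alpha\in\mathcal I}\operatorname{PerfMatch}(\Omega_\alpha)^{m_\alpha},
\]
where $\Omega_\alpha$ is the planar graph produced by the substitution for $\alpha$. The constants $c$ form one more substitution, which uses only isolated weighted edges.

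If $z(f)\ne0$, take $c=z(f)$ and obtain $g$ from the polynomial coordinates of the big cell. This proves the last claim.
\end{proof}

\section{Completing the Dichotomy}

\begin{theorem}\label{thm:core}
Let $\F$ be a gapped set of boxes with entries in $\K$. Exactly one of the following holds.
\begin{enumerate}
\item We have $\dim F_k=2^{\Omega(k)}$, and $\Pl(\F_0)$ is \#P-hard for some finite $\F_0\subseteq\F$.
\item We have $\dim F_k=O(k^2)$, and $\Pl(\F_0)$ is matchgate solvable for every finite $\F_0\subseteq\F$. It remains computable in polynomial time if instances may also contain boxes $f\in\F$ of bounded arity with $z(f)\ne0$, given by their tables.
\end{enumerate}
\end{theorem}
\begin{proof}
If some $r_{k,\alpha}$ does not tend to infinity, apply Lemma~\ref{lem:hard}. Otherwise Lemma~\ref{lem:rank} and~\eqref{eq:dim} give the quadratic bound, and Lemma~\ref{lem:subst} handles all networks over $X$. It remains to treat the boxes of $\F_0$ that lie outside $X$.

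We may assume that each of them has a partner. The list $(f,f')$ is neutral, so $R_f\in X$ by Lemma~\ref{lem:irr}. By the same lemma, the tensor product of any neutral multiset lies in $X$.

A union of neutral multisets is neutral. Conversely, suppose that $\mu$ and $\mu+\mu'$ are neutral. In a nonzero closed network for $\mu+\mu'$, merge the members of $\mu$ by Lemma~\ref{lem:move}. The merged box and the new boxes $R_f$ lie in $X$, so $\mu'$ is neutral.

By Dickson's lemma, there are finitely many minimal nonempty neutral multisets over $\F_0$. Given an instance, repeatedly remove such a multiset from its boxes outside $X$. If a nonempty remainder is left, those boxes were not neutral, and the value is $0$. Otherwise merge each removed group by Lemma~\ref{lem:move}. All boxes now lie in $X$, and the new ones come from a fixed finite set. Split the vertex boxes, take an upright drawing, and apply Lemma~\ref{lem:subst}.
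\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first part is Theorem~\ref{thm:core} for $A=\C^n$. A positive nonsingular matrix satisfies the hypothesis by Perron's theorem.

For the second part, let $A$ be the algebra of $n\times n$ matrices with its usual trace. Read a Holant gadget $f$ of even arity as the box
\[
(E_{x_1x_2},\dots,E_{x_{2k-1}x_{2k}})\longmapsto f(x_1,\dots,x_{2k}),
\]
where the $E_{xy}$ are matrix units. Let $\F'$ consist of all these boxes. It is gapped by hypothesis. A wire over $A$ is a pair of parallel Holant edges, and $\tau_d$ is a set of $d$ noncrossing arcs. So a network over a finite subset of $\F'$ is a planar Holant instance over $\F$, with a factor $n$ for each bare loop. This transfers hardness.

Conversely, a Holant instance has an even number of constraints of odd arity. Merge them in pairs by Lemma~\ref{lem:move}, whose proof applies equally to Holant gadgets. Each $R_f$ has even arity, so all degrees are now even. In each connected component, color the faces properly with black and white. Place a vertex box in each black face and join it to the corners of that face. The result is a network with the same value over a fixed finite subset of $\F'$. This transfers matchgate solvability.
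\end{proof}

\appendix
\section{Extension to Matrices with Proportional Rows}\label{app}

We prove Theorem~\ref{thm:gh}. The first lemma is the planar form of the first pinning lemma of~\cite{CCL}; see also~\cite{LM}. The normalization of proportional rows follows~\cite[Appendix C]{CT}.

\begin{lemma}\label{lem:root}
An oracle for $\PlCSP(\F)$ computes the value of a connected instance in which one variable is pinned to a given element.
\end{lemma}
\begin{proof}
For a connected rooted instance $\Omega$, let $u_\Omega\in\C^n$ list its values with the root pinned. Gluing at the root multiplies these vectors entrywise. They therefore span a unital subalgebra of $\C^n$, which consists of the functions constant on the parts of some partition. The indicator of a part $D$ is a fixed linear combination of vectors $u_{\Omega'}$. Gluing these $\Omega'$ to $\Omega$ gives $\sum_{i\in D}u_\Omega(i)$, and all terms of this sum are equal.
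\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gh}]
By Lemma~\ref{lem:root}, the problem for each connected component of $M$ reduces to $\PlGH(M)$. For connected $G$, the value $Z_M(G)$ is the sum of the values for the components. So assume that $M$ is nonzero and has connected support.

\emph{Removing proportional rows.} Conjugation preserves multiplicative relations, so $\overline M$ is available by Lemma~\ref{lem:interp}. Put
\[
Q=M\circ\overline M,\qquad s_i=\Bigl(\sum_jQ_{ij}^2\Bigr)^{1/4},
\]
where $\circ$ is the entrywise product. The unaries $s^{\pm1}$ are available by the same lemma.

Group the rows of $M$ into classes of positive multiples, and write $[i]$ for the class of $i$. Then $M_{ij}=s_is_jC_{[i][j]}$ for a symmetric matrix $C$ on the classes. By hypothesis, the rows of $C\circ\overline C$ are pairwise nonproportional. Summing within classes expresses $Z_M(G)$ as an instance with edge matrix $C$, in which each vertex of degree $d$ carries the positive unary
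\[
w_d(a)=\sum_{i\in a}s_i^d .
\]

Conversely, the available matrix $\bigl((Q^2)_{ij}/(s_i^2s_j^2)\bigr)$ lists the cosines between the rows of $Q$. Its entrywise powers converge to the indicator of the relation $[i]=[j]$, which is therefore available. So are the class sizes, their reciprocals, and each fixed $w_d$. Weighting a variable by the reciprocal of its class size turns it into a variable over the classes. Hence the problem on the classes, with $C$, $\overline C$ and finitely many $w_d$, reduces to $\PlGH(M)$.

\emph{A gapped gadget.} Write $H=C\circ\overline C$. If its support is not bipartite, let $D_0$ be the set of all classes. Otherwise let $D_0,D_1$ be the two sides. For large $\ell$, the matrix $H^{2\ell}$ is entrywise positive on $D_0$. It has the same kernel as $H$, so it is a Gram matrix of pairwise nonparallel vectors. After its diagonal is normalized, its entrywise powers tend to the identity. A high entrywise power is therefore positive and nonsingular on $D_0$.

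In the nonbipartite case, apply Theorem~\ref{thm:core} to $\{C,\overline C,w_0,w_1,\dots\}$. Since $z(w_d)>0$, both alternatives transfer to $\PlGH(M)$.

\emph{The bipartite case.} Let $R$ be the gadget with
\[
R(x_1,\dots,x_p;y)=\prod_{j=1}^pH_{x_jy}\qquad(x_j\in D_0,\ y\in D_1).
\]
For large $p$, the matrix $R^\T R$, which is the entrywise $p$-th power of $H^2$ on $D_1$, is nonsingular. So $\Theta=R(R^\T R)^{-2}R^\T$ is available, and $R^\T\Theta R$ is the identity on $D_1$.

Let $\F$ consist of $\Theta$ and all gadgets over $C$, $\overline C$ and the $w_d$ whose variables are assigned to sides and whose legs all lie in $D_0$. It is a gapped set for $A=\C^{D_0}$. By Lemma~\ref{lem:root}, which lets us fix the sides in each connected component, every finite subset of $\F$ reduces to $\PlGH(M)$.

In the other direction, $Z_M(G)$ vanishes unless $G$ is bipartite. For connected bipartite $G$, it is a sum over the two assignments of sides. In each term, split the variables over $D_1$ into vertex boxes of degree at most three, and replace every wire over $D_1$ by $R^\T\Theta R$. The resulting network uses a fixed finite subset of $\F$, together with the boxes $w_d|_{D_0}$ and $R\,w_d|_{D_1}$. These have bounded arity and positive sums. Theorem~\ref{thm:core} completes the proof.
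\end{proof}

\end{document}
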